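\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\newcommand{\co}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Gt}{\Gamma_{\mathrm{t}}}

\title[A $p$-adic mass formula]{A $p$-adic mass formula for wildly ramified extensions with arbitrary Galois closure group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

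\begin{abstract}
For every finite group $G$, we show that the number of $G$-extensions of $\F_q((t))$ with discriminant valuation $m$ is divisible by a power of $q$ whose exponent grows linearly in $m$, with the best possible slope. The total number of $G$-extensions, usually infinite, therefore has a $p$-adic value. If $G$ is $p$-solvable, or $\F_q$ contains enough roots of unity, this value is the number of absolutely simple projective $\F_q[G]$-modules. The formula is equivalent to Alperin's weight conjecture. We also obtain congruences for the discriminant counts over $p$-adic fields, and an exact count in terms of Alperin weights when $G$ has abelian Sylow $p$-subgroups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a nonarchimedean local field with residue field $\F_q$ of characteristic $p$. Put $e_K=v_K(p)$, so that $e_K=\infty$ when $K=\F_q((t))$. Let $\Gamma$ be the absolute Galois group of $K$, and let $G$ be a finite group, given as a subgroup of some $S_n$. A homomorphism $\rho:\Gamma\to G$, always assumed continuous, determines an \'etale $K$-algebra of degree $n$. Denote the valuation of its discriminant by $d(\rho)$, and set
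$$
N_m^G=\#\{\rho\in\Hom(\Gamma,G): d(\rho)=m\}.
$$
By M\"obius inversion, these numbers determine how many extensions of $K$ have a given discriminant valuation and Galois closure group.

For $G=S_n$ they are known from the work of Krasner \cite{Kra}, and their sum with weights $q^{-m}$ is given by the mass formulae of Serre \cite{Ser78} and Bhargava \cite{Bha}. Kedlaya \cite{Ked} studied such sums for other groups and found that they need not be uniform in $K$. Monnet \cite{Mon}, refining work of Wei and Ji \cite{WJ}, counted totally ramified quartic extensions of $2$-adic fields by discriminant and Galois closure group. In characteristic $p$ there are counts, by discriminant or by the last ramification break, for abelian groups \cite{Gun}, for some groups of nilpotency class two \cite{GS}, and for certain Frobenius groups \cite{KM,Seg}. Characters of $G$ appear in Yamagishi's formula \cite{Yam}, which counts extensions of a $p$-adic field with a given $p$-group and no condition on the discriminant.

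Each of these results concerns a restricted family of groups, and the answers are intricate already in degree four. In this paper we prove two laws that the numbers $N_m^G$ obey for every $G$. The first is a sharp divisibility by powers of $q$. The second is a mass formula in which all extensions have the same weight and the sum converges $p$-adically. Its value comes from the modular representation theory of $G$.

\subsection{Outline and key results}

Let $z_q(G)$ be the number of absolutely simple projective $\F_q[G]$-modules, up to isomorphism. If $\F_q$ is a splitting field, this is the number of irreducible complex characters of \emph{defect zero}, meaning those $\chi$ with $p\nmid |G|/\chi(1)$. Call the pair $(G,q)$ \emph{admissible} if $G$ is $p$-solvable, or if $q\equiv1$ modulo the prime-to-$p$ part of the exponent of $G$. Galois groups over $K$ are solvable, so they are admissible for every $q$. Our main result is the following.

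\begin{theorem}\label{thm-mass}
Let $K=\F_q((t))$ and let $(G,q)$ be admissible. Then the series below converges in $\Q_p$, and
$$
\frac1{|G|}\sum_{m\ge0}N_m^G=z_q(G).
$$
\end{theorem}

For instance, the right-hand side is the number of $p$-core partitions of $n$ when $G=S_n$, and it is $1$ when $G=\mathrm{SL}_r(\F_p)$. Theorem~\ref{thm-mass} is the limit of a congruence that holds over all local fields. For $m\ge n$, put
$$
\kappa(m)=\min\Big\{\Big\lfloor\frac mn\Big\rfloor-1,\ (p-1)\Big\lfloor\frac{e_K}{p}\Big\rfloor\Big\}.
$$

\begin{theorem}\label{thm-cong}
Let $K$ be any nonarchimedean local field and let $m\ge n$. Then $q^{\kappa(m)}$ divides $N_m^G$ for every $G\le S_n$. If $(G,q)$ is admissible, then
$$
\sum_{j<m}N_j^G\equiv |G|\cdot z_q(G)\pmod{q^{\kappa(m)}}.
$$
\end{theorem}

The divisibility holds for each ramification filtration separately. Let $(\Gamma^u)_{u\ge-1}$ be the upper ramification filtration. The \emph{type} of $\rho$ is the family of subgroups $(\rho(\Gamma^u))_{u\ge-1}$ of $G$. If $\rho$ is wildly ramified, its \emph{depth} is the largest $u$ with $\rho(\Gamma^u)\neq1$. Let $\delta(\rho)\in\Q$ be the value of $v_K$ on the different of the Galois extension cut out by $\rho$. The depth, $\delta(\rho)$ and $d(\rho)$ depend only on the type. We prove the next theorem in Sections~\ref{sec-type} and \ref{sec-normal}.

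\begin{theorem}\label{thm-div}
Fix a wildly ramified type with inertia group $I$, depth $u$ and different valuation $\delta$. Let $N$ be the number of homomorphisms $\Gamma\to G$ of this type.
\begin{enumerate}
\item If $u<e_K$, which is automatic in characteristic $p$, then $N$ is divisible by $|I|\cdot q^{\lfloor\delta\rfloor-1}$.
\item In all cases, $N$ is divisible by $q^{(p-1)\lfloor\min\{u/p,\ e_K/(p-1)\}\rfloor}$.
\end{enumerate}
\end{theorem}

Part (1) is sharp: for $G=C_p$ in characteristic $p$, every type has $N=p(q-1)q^{\lfloor\delta\rfloor-1}$.

In Section~\ref{sec-general} we evaluate the sum. For a finite group $X$, let $l_q(X)$ be the number of absolutely simple $\F_q[X]$-modules. An \emph{$\F_q$-weight} of $X$ is a pair $(Q,S)$, where $Q$ is a possibly trivial $p$-subgroup and $S$ is an absolutely simple projective $\F_q[N_X(Q)/Q]$-module. Alperin's weight conjecture \cite{Alp}, in the Galois form proposed by Navarro \cite{Nav}, asserts that $l_q(X)$ is the number of conjugacy classes of such pairs:
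\begin{equation}\label{eq-W}\tag{W}
l_q(X)=\sum_{[Q]}z_q(N_X(Q)/Q).
\end{equation}
Here $[Q]$ runs over the conjugacy classes of $p$-subgroups.

\begin{theorem}\label{thm-equiv}
For every pair $(G,q)$, admissible or not, Theorems~\ref{thm-mass} and \ref{thm-cong} hold with $z_q(G)$ replaced by the integer $a_q(G)$ of Definition~\ref{def-a}. Moreover, the following are equivalent:
\begin{enumerate}
\item The formula of Theorem~\ref{thm-mass} holds over $\F_q((t))$ for every subquotient of $G$.
\item The identity \eqref{eq-W} holds for every subquotient of $G$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{thm-equiv} uses no case of \eqref{eq-W}. To pass from $a_q$ to $z_q$ we quote two cases, stated in Theorem~\ref{thm-quoted}: Turull's theorem for $p$-solvable groups \cite{Tur}, and the proof of Alperin's conjecture in the recent preprint \cite{OAI}. The latter is needed only for groups that are not $p$-solvable.

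Theorem~\ref{thm-mass} sees only the weights with $Q=1$. In Section~\ref{sec-abelian} we show that the other weights also count extensions.

\begin{theorem}\label{thm-abelian}
Let $(G,q)$ be admissible, and suppose that the Sylow $p$-subgroups of $G$ are abelian and killed by $p^a$, where $a\ge1$. Let $v$ be a positive multiple of $p^a$ with $v\le pe_K/(p-1)$. Then
$$
\frac{\#\Hom(\Gamma/\Gamma^v,G)}{|G|}=\sum_{[Q,S]}\#\Hom\big(U_K^{(1)}/U_K^{(v)},\,Q\big),
$$
where the sum is over the conjugacy classes of $\F_q$-weights of $G$.
\end{theorem}

We do not obtain closed formulae for the individual numbers $N_m^G$. We also do not know whether Theorem~\ref{thm-div}(1) remains true for $u\ge e_K$.

\subsection{Application: Prescribed Galois closure groups and local asymptotics}

Suppose that $G\le S_n$ is transitive. Let $\cE_m^G$ be the set of isomorphism classes of separable field extensions of $K$ of degree $n$ and discriminant valuation $m$ whose Galois closure group is $G$, as a permutation group. Put $c_G=[N_{S_n}(G):C_{S_n}(G)]$, and let $\mu$ be the M\"obius function of the subgroup lattice of $G$.

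\begin{corollary}\label{cor-closure}
Let $G\le S_n$ be transitive and solvable. For every $K$ and every $m\ge n$,
$$
c_G\sum_{j<m}\#\cE_j^G\equiv\sum_{H\le G}\mu(H,G)\,|H|\,z_q(H)\pmod{q^{\kappa(m)}}.
$$
\end{corollary}

In characteristic $p$, the local analogue of Malle's problem concerns the series
$$
Z_G(T)=\frac1{|G|}\sum_mN_m^GT^m.
$$
Whenever this series is rational, we can identify the constant term of the counting function and constrain all its other terms.

\begin{corollary}\label{cor-malle}
Let $K=\F_q((t))$, let $(G,q)$ be admissible, and suppose that $Z_G$ is a rational function. Then $Z_G(1)=z_q(G)$, and for all large $m$ we have
$$
\frac1{|G|}\sum_{j\le m}N_j^G=z_q(G)+\sum_iP_i(m)\alpha_i^m,
$$
where the $P_i$ are polynomials and each $\alpha_iq^{-1/n}$ is an algebraic integer.
\end{corollary}

By the wild McKay correspondence \cite{WY,Yas}, for each $k\ge1$ the number $q^{2kn}Z_G(q^{-k})$ is the stringy point count of $\mathbb{A}^{2kn}/G$. When $p\nmid|G|$, the value at $k=0$ counts irreducible representations, as in the classical correspondence. Theorem~\ref{thm-mass} extends this last statement to the wild case: the representations that are still counted are the projective ones. Both corollaries are proved in Section~\ref{sec-general}.

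\subsection{Correctness of results}

No computer calculations were made. We record two comparisons with known formulae.

Let $p=2$ and $q=2^f$. The subgroups of $S_4$ with $z_q\neq0$ are $1$, $C_3$ and $S_3$. The right-hand side of Corollary~\ref{cor-closure}, divided by $c_G=24$, is shown below, next to the totals obtained by summing the formulae of \cite[Theorems~1.1 and 1.2]{Mon} over $m$.
$$
\begin{array}{c|cc|cc}
&\multicolumn{2}{c|}{f\text{ odd}}&\multicolumn{2}{c}{f\text{ even}}\\
G&\text{predicted residue}&\text{total}&\text{predicted residue}&\text{total}\\\hline
S_4&-1&q^{2e_K}-1&0&0\\
A_4&-\frac13&\frac13(q^{2e_K}-1)&-\frac43&\frac43(q^{2e_K}-1)
\end{array}
$$

Next let $G=S_p$ and $K=\F_q((t))$, and let $P$ be the number of partitions of $p$. The tame algebras contribute $P-1$ to the left-hand side of Theorem~\ref{thm-mass}. By Krasner's formula, the wild ones contribute
$$
\sum_{j\ge1,\ p\nmid j}(q-1)q^{\lfloor j/p\rfloor}=\frac{(p-1)(q-1)}{1-q}=1-p.
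$$
The total is $P-p$. This is the number of partitions of $p$ that are not hooks, which is $z_q(S_p)$.

\subsection{Index of notation}
\begin{enumerate}
\item $\co_F$, $\p_F$, $U_F^{(i)}=1+\p_F^i$: the valuation ring, maximal ideal and higher unit groups of a complete discretely valued field $F$.
\item $\Gamma^u$: the upper ramification groups. Here $\Gamma^{-1}=\Gamma$, and $\Gamma^u$ is the inertia group for $-1<u\le0$.
\item $W$ and $\Gt=\Gamma/W$: the wild inertia group and the tame quotient.
\item $Z^1$: the group of continuous $1$-cocycles.
\item $l_q(X)$ and $z_q(X)$: the numbers of absolutely simple, and of absolutely simple projective, $\F_q[X]$-modules.
\item $s_X(H)$ and $a_q(X)$: the alternating sums of Definition~\ref{def-a}.
\item $\overline N(Q)$: the group $N_X(Q)/Q$, when the ambient group $X$ is understood.
\end{enumerate}

\section{The case of a fixed ramification type}\label{sec-type}

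In this section $K=\F_q((t))$, $k=\overline{\F}_q$ and $\breve K=k((t))$. We divide the homomorphisms of a given type into packets, by changing the variable $t$ over $k$, and we find the size of each packet. Changes of variable were used in a related way by Lubin \cite{Lub} for cyclic $p$-groups. The equivariant derivations below are those of the deformation theory of Bertin and M\'ezard \cite{BM}.

\subsection{Packets}

Fix a subgroup $I\le G$ and an element $g\in N_G(I)$.

\begin{definition}
A \emph{cover} is a triple $(M,\phi,y)$ consisting of:
\begin{enumerate}
\item A field $M\cong k((\pi))$, with a faithful action of $I$ by continuous $k$-automorphisms.
\item A continuous automorphism $\phi$ of $M$, acting on $k$ as the $q$th power map, such that $\phi x\phi^{-1}=gxg^{-1}$ for all $x\in I$.
\item A uniformiser $y$ of $M^I$ fixed by $\phi$.
\end{enumerate}
We regard $M$ as an extension of $\breve K$ via $t\mapsto y$. Two covers $(M,\phi,y)$ and $(M',\phi',y')$ lie in the same \emph{packet} if some continuous $I$-equivariant $k$-isomorphism $M\to M'$ sends $y$ to $y'$ modulo $y'^2$. It need not respect $\phi$ and $\phi'$. The \emph{mass} of a packet is the sum of $1/\#\Aut(M,\phi,y)$ over its isomorphism classes of covers.
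\end{definition}

\begin{lemma}\label{lem-dict}
The homomorphisms $\rho:\Gamma\to G$ that have inertia group $I$ and send Frobenius elements into $gI$ correspond bijectively to the isomorphism classes of covers equipped with a $\breve K$-embedding $M\to\breve K^{\mathrm{sep}}$. A packet of mass $w$ gives exactly $|I|w$ homomorphisms, all of the same type.
\end{lemma}
\begin{proof}
The Weil group of $K$ consists of the automorphisms of $\breve K^{\mathrm{sep}}$ that act on $\breve K$ as an integer power of the coefficientwise Frobenius. Given $\rho$, let $M$ be the fixed field of $\ker(\rho|_{\Gamma^0})$, let $y=t$, and let $\phi$ be the restriction to $M$ of any Frobenius element with image $g$.

Conversely, given an embedded cover, $\phi$ extends to a Frobenius element. Hence the Weil group acts on $M$ through $I\rtimes\langle\phi\rangle$. Sending $\phi$ to $g$ gives a homomorphism to $G$, which extends to $\Gamma$. These constructions are mutually inverse.

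A cover has $|I|$ embeddings, permuted freely by its automorphism group. This gives the count. Finally, $\rho(\Gamma)=\langle I,g\rangle$, and the other groups $\rho(\Gamma^u)$ depend only on the action of $I$ on $M$.
\end{proof}

\subsection{Computing the mass of a packet}

Fix a cover $(M,\phi,t)$ and a uniformiser $\pi$ of $M$. Put $E=|I|$ and $D=v_M(dt/d\pi)$, so that $\delta=D/E$. Let $\cA$ be the group of continuous $k$-automorphisms of $M$, and put
$$
\cA^r=\{b\in\cA: b(\pi)\equiv\pi \pmod{\pi^{r+1}}\},\qquad \cA_r=\cA/\cA^r.
$$
The group $\cA_r$ is a linear algebraic group over $k$, acting faithfully on $\co_M/\pi^{r+1}$. Define
$$
Y=t+t^2k[[t]],\qquad C=\{b\in\cA: b\text{ commutes with }I\text{ and }b(t)\in Y\}.
$$
Choose $\omega\in M$ with $\sum_{x\in I}x(\omega)=1$. Then choose a positive integer $R$ so large that
$$
r:=E(R+1)-D-1\ \ge\ \max\{1,\,D,\,-v_M(\omega)\}.
$$
Write $\overline C$ for the image of $C$ in $\cA_r$.

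\begin{lemma}\label{lem-packet}
The subgroup $\overline C$ is closed, and the packet of $(M,\phi,t)$ has mass $q^{R-1-\dim\overline C}$.
\end{lemma}
\begin{proof}
The group $C$ is the inverse limit of closed subgroups $C_s\le\cA_s$, namely those consisting of the elements that commute with $I$ and for which $b(\pi)/\pi$ reduces to an $E$th root of unity. The images of the $C_s$ in any fixed $\cA_j$ are closed and decreasing, so they stabilise. By the Mittag-Leffler condition, the stable image is the image of $C$. Thus $\overline C$ is closed. Its identity component lies in $\cA^1/\cA^r$, and so is unipotent.

Every cover in the packet is isomorphic to $(M,c\phi,y)$ for some $(c,y)\in C\times Y$ with $c\phi(y)=y$. The isomorphisms between such covers are the elements $b\in C$, acting by
$$
(c,y)\longmapsto(bc\phi b^{-1}\phi^{-1},\,b(y)).
$$

Let $y\in Y$ and write $y=f(\pi)$ with $f\in k[[X]]$. Then $v_M(f'(\pi))=D\le r$. By Hensel's lemma, $h\mapsto f(\pi+h)-f(\pi)$ is a bijection from $\pi^{r+1}\co_M$ to $\pi^{r+1+D}\co_M=t^{R+1}\co_M$. In other words, $b\mapsto b(y)$ is a bijection
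$$
\cA^r\longrightarrow y+t^{R+1}\co_M.
$$
It carries conjugation by $I$ to the natural action of $I$. Taking fixed points, we find that $C\cap\cA^r$ acts freely on $Y$, and that its orbits are the congruence classes modulo $t^{R+1}$.

Let $\overline Y$ be the set of these classes, an affine space of dimension $R-1$. Replacing $(C,Y)$ by $(\overline C,\overline Y)$ changes neither the isomorphism classes of pairs $(c,y)$ nor their automorphism groups. Indeed, once lifts to $Y$ have been chosen, freeness of the action gives unique lifts of the elements $c$ and of the isomorphisms $b$. The mass is therefore
$$
\sum_{[c]}\frac{\#\overline Y^{c\phi}}{\#\overline C^{c\phi}},
$$
where $[c]$ runs over the $\phi$-conjugacy classes of $\overline C$, and $c\phi$ acts on $\overline C$ by conjugation.

Each $c\phi$ acts bijectively and $q$-semilinearly on $k[[t]]/t^{R+1}$ and on $\co_M/\pi^{r+1}$. It thus defines $\F_q$-structures on $\overline Y$ and $\overline C$. In particular $\#\overline Y^{c\phi}=q^{R-1}$. By Lang's theorem, the classes $[c]$ correspond to the $\phi$-conjugacy classes of the finite group $\pi_0(\overline C)$, and
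$$
\#\overline C^{c\phi}=q^{\dim\overline C}\cdot\#\pi_0(\overline C)^{c\phi}.
$$
The orbit--stabiliser formula gives $\sum_{[c]}1/\#\pi_0(\overline C)^{c\phi}=1$, which completes the proof.
\end{proof}

\begin{lemma}\label{lem-dim}
We have $\dim\overline C\le R-\lfloor\delta\rfloor$.
\end{lemma}
\begin{proof}
Let $\Theta^j=\pi^{j+1}\co_M\,\frac{d}{d\pi}$, with $I$ acting by conjugation. The Lie algebra of $\cA_{2r}$ is $\Theta^0/\Theta^{2r}$. Viewing automorphisms as operators on $\co_M/\pi^{2r+1}$, the map $b\mapsto b-\mathrm{id}$ is an $I$-equivariant isomorphism from $\cA^r/\cA^{2r}$ to the vector group $\Theta^r/\Theta^{2r}$.

Let $B$ be the centraliser of $I$ in $\cA_{2r}$. Its Lie algebra lies in $(\Theta^0/\Theta^{2r})^I$. The map $B\to\cA_r$ has kernel $(\Theta^r/\Theta^{2r})^I$, and its image contains $\overline C$. Hence
$$
\dim\overline C\le\dim(\Theta^0/\Theta^{2r})^I-\dim(\Theta^r/\Theta^{2r})^I=\dim J,
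$$
where $J$ is the image of $(\Theta^0/\Theta^{2r})^I$ in $\Theta^0/\Theta^r$.

Suppose that $\theta\in\Theta^0$ is invariant modulo $\Theta^{2r}$. The derivation $\theta'=\sum_{x\in I}x(\omega\theta)$ is invariant, and
$$
\theta'-\theta=\sum_{x\in I}x(\omega)\,(x\theta-\theta)\in\Theta^r
$$
by the choice of $r$. Therefore $J=(\Theta^0)^I/(\Theta^r)^I$.

The invariant continuous $k$-derivations of $M$ form the space $k((t))\frac d{dt}$, and $t^{i+1}\frac d{dt}$ lies in $\Theta^j$ exactly when $E(i+1)-D\ge j+1$. For $j=0$ this says that $i\ge\lfloor\delta\rfloor$. For $j=r$ it says that $i\ge R$. So $\dim J=R-\lfloor\delta\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-div}(1)]
Suppose first that $K=\F_q((t))$. There are finitely many homomorphisms of the given type \cite{Kra}. Sort them by the coset $gI$ containing the image of Frobenius, and then into packets. By Lemmas~\ref{lem-dict}, \ref{lem-packet} and \ref{lem-dim}, each packet contributes $|I|q^c$ homomorphisms, for some integer $c\ge\lfloor\delta\rfloor-1$.

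If $K$ has characteristic zero, then $\co_K/\p_K^{e_K}\cong\F_q[t]/t^{e_K}$. By Deligne's theorem \cite{Del}, the filtered group $\Gamma/\Gamma^{e_K}$ is isomorphic to the corresponding quotient for $\F_q((t))$. Homomorphisms of depth less than $e_K$ factor through this quotient, so the first case applies.
\end{proof}

\section{The case of a normal $p$-subgroup}\label{sec-normal}

From now on $K$ may have either characteristic. We count the cocycles by which a homomorphism can be twisted inside an abelian normal $p$-subgroup. Such twisting is standard; compare \cite{GS}.

\begin{lemma}\label{lem-tame}
Let $A$ be a finite $\Gt$-module of $p$-power order. Then $H^2(\Gt,A)=0$ and $\#Z^1(\Gt,A)=|A|$. Consequently, if $Q$ is a normal $p$-subgroup of a finite group $X$, every homomorphism $\Gt\to X/Q$ has exactly $|Q|$ lifts $\Gt\to X$.
\end{lemma}
\begin{proof}
Tame inertia has order prime to $p$, so $H^i(\Gt,A)=H^i(\widehat\Z,A^{\Gamma^0})$. Thus $H^2=0$ and $\#H^1=\#H^0$, which gives $\#Z^1=|A|$. For the last claim, lift successively along the derived series of $Q$.
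\end{proof}

\begin{lemma}\label{lem-cocycles}
Let $A$ be a finite $\Gt$-module killed by $p^a$, where $a\ge1$. Let $v$ be a positive multiple of $p^a$ with $v\le pe_K/(p-1)$. Then
$$
\#Z^1(\Gamma/\Gamma^v,A)=|A|\cdot\#\Hom\big(U_K^{(1)}/U_K^{(v)},A\big),
$$
whatever the action on $A$. For $a=1$, this number is $|A|\cdot q^{(v-v/p)\dim_{\F_p}A}$.
\end{lemma}
\begin{proof}
Inflation--restriction and Lemma~\ref{lem-tame} give
$$
\#Z^1(\Gamma/\Gamma^v,A)=|A|\cdot\#\Hom_\Gamma(W/\Gamma^v,A).
$$
Choose a finite tame Galois extension $F/K$ whose absolute Galois group $\Gamma_F$ acts trivially on $A$. Let $T=\Gal(F/K)$ and $e_0=e(F/K)$. By Lemma~\ref{lem-tame} over $F$, every $\Gamma_F$-invariant homomorphism $W\to A$ extends to $\Gamma_F$. Since $\Gamma^v=\Gamma_F^{e_0v}$, class field theory yields
$$
\Hom_\Gamma(W/\Gamma^v,A)=\Hom_T(V_v,A),\qquad V_v:=U_F^{(1)}/U_F^{(e_0v)}.
$$

We write $V_v$ additively. By the bound on $v$, the $p$th power map sends $U_F^{(e_0v/p)}$ into $U_F^{(e_0v)}$, and it induces isomorphisms $U_F^{(i)}/U_F^{(i+1)}\to U_F^{(pi)}/U_F^{(pi+1)}$ for $0<i<e_0v/p$. It follows that $pV_v\cong V_{v/p}$, and that $V_v/pV_v$ has a filtration with graded pieces
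$$
\p_F^i/\p_F^{i+1},\qquad 0<i<e_0v,\quad p\nmid i.
$$
These are semilinear representations of $T$ over the residue field of $F$, on which a Sylow $p$-subgroup of $T$ acts faithfully. Hence they are projective over $\F_p[T]$. They depend only on $i$ modulo $e_0$. Their sum over a full set of residues is $\co_F/\p_K\co_F$, which is isomorphic to $\F_q[T]$ by Noether's theorem. Each residue occurs $v-v/p$ times in the list. Writing $q=p^f$, we conclude that for $0\le j<a$ the module $p^jV_v/p^{j+1}V_v$ is free over $\F_p[T]$, of rank
$$
r_j=f\cdot(v/p^j-v/p^{j+1}).
$$

Put $r_a=0$ and $V=V_v/p^aV_v$. The kernels of the maps $p^j:V/pV\to p^jV/p^{j+1}V$, for $0\le j\le a$, form a flag whose successive quotients are free, by the Krull--Schmidt theorem. Choose a basis adapted to this flag. A basis vector in the $j$th kernel has a lift to $V$ that is killed by $p^j$. These lifts define a surjection
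$$
\bigoplus_{j=1}^a(\Z/p^j)[T]^{\,r_{j-1}-r_j}\longrightarrow V
$$
between groups of the same order. Therefore $\#\Hom_T(V_v,A)=\prod_j|A[p^j]|^{r_{j-1}-r_j}$. This depends neither on $F$ nor on the action, so we may compute it with the trivial action and $F=K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-div}(2)]
Put $v=p\lfloor\min\{u/p,\ e_K/(p-1)\}\rfloor$, which we may assume to be positive. Let $\rho$ have the given type and let $A=\rho(\Gamma^u)$. As the last nontrivial ramification group, $A$ is elementary abelian, normal in $\rho(\Gamma)$, and central in $\rho(W)$ \cite[Chapter~IV]{Ser79}.

The homomorphisms $\rho':\Gamma\to\rho(\Gamma)$ that agree with $\rho$ both modulo $A$ and on $\Gamma^v$ are the twists of $\rho$ by $Z^1(\Gamma/\Gamma^v,A)$. We claim that $\rho'(\Gamma^w)=\rho(\Gamma^w)$ for all $w$. This is clear for $w\ge v$. For $w<v$, the two groups agree modulo $A$, and both contain $\rho'(\Gamma^u)=\rho(\Gamma^u)=A$, because $v\le u$.

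The homomorphisms of the given type are thus partitioned into such sets of twists. By Lemma~\ref{lem-cocycles}, each set has size divisible by $q^{v-v/p}$.
\end{proof}

\begin{corollary}\label{cor-type}
Let $m\ge n$. For each type with $d(\rho)\ge m$, the number of homomorphisms of that type is divisible by $q^{\kappa(m)}$.
\end{corollary}
\begin{proof}
Let $o(H)$ be the number of orbits of a subgroup $H\le S_n$. The formulae for the Artin conductor and the different \cite[Chapters~IV and VI]{Ser79} read
\begin{equation}\label{eq-conductor}
d(\rho)=\int_{-1}^\infty\big(n-o(\rho(\Gamma^w))\big)\,dw,\qquad
\delta(\rho)=\int_{-1}^\infty\Big(1-\frac1{|\rho(\Gamma^w)|}\Big)\,dw.
\end{equation}
Since $o(H)\ge n/|H|$, we have $\delta(\rho)\ge m/n\ge1$, and in particular the type is wild. Apply part (1) of Theorem~\ref{thm-div} if its depth is less than $e_K$, and part (2) otherwise.
\end{proof}

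\section{The case of an arbitrary group}\label{sec-general}

\subsection{Reduction to tame homomorphisms}

We use Quillen's cancellation of chains of $p$-subgroups \cite{Qui}. The same device underlies the reformulations of Alperin's conjecture by Kn\"orr and Robinson \cite{KR} and by Th\'evenaz \cite{The}.

\begin{definition}\label{def-a}
Let $X$ be a finite group. Let $\sigma$ range over the chains $Q_1<\dots<Q_r$ of nontrivial $p$-subgroups of $X$, including the empty chain. Write $|\sigma|=r$ and $X_\sigma=\bigcap_iN_X(Q_i)$, with $X_\sigma=X$ for the empty chain. For $H\le X$, put
$$
s_X(H)=\sum_{\sigma:\ H\le X_\sigma}(-1)^{|\sigma|},\qquad
a_q(X)=\sum_{[\sigma]}(-1)^{|\sigma|}\,l_q(X_\sigma),
$$
where the second sum is over conjugacy classes of chains.
\end{definition}

\begin{lemma}\label{lem-chains}
Let $H\le X$.
\begin{enumerate}
\item If $H$ has a nontrivial normal $p$-subgroup, then $s_X(H)=0$.
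\item We have $\sum_Qs_{\overline N(Q)}(HQ/Q)=1$, where $Q$ runs over the $p$-subgroups of $X$ normalised by $H$, including $Q=1$.
\item We have $\sum_{\tau\in\Hom(\Gt,X)}s_X(\im\tau)=|X|\,a_q(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the poset of nontrivial $p$-subgroups of $X$ normalised by $H$. Then $s_X(H)=1-\chi(\mathcal S)$, where $\chi$ is the Euler characteristic. If $P\neq1$ is a normal $p$-subgroup of $H$, the inclusions $Q\le QP\ge P$ contract $\mathcal S$ to a point. This proves (1).

Sorting the nonempty chains by their smallest term gives
$$
s_X(H)=1-\sum_{Q\in\mathcal S}\big(1-\chi(\mathcal S_{>Q})\big).
$$
For $P\in\mathcal S_{>Q}$ we have $Q<N_P(Q)\le P$. So $P\mapsto N_P(Q)$ is a deformation retraction of $\mathcal S_{>Q}$ onto the subposet of groups contained in $N_X(Q)$. Hence $1-\chi(\mathcal S_{>Q})=s_{\overline N(Q)}(HQ/Q)$, which proves (2).

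A homomorphism $\Gt\to X$ amounts to a pair $(x,y)\in X^2$ with $xyx^{-1}=y^q$, and such a $y$ has order prime to $p$. The number of these pairs is $|X|$ times the number of $p$-regular classes fixed by the $q$th power map. By Brauer's permutation lemma, applied to the table of Brauer characters,
\begin{equation}\label{eq-tame}
\#\Hom(\Gt,X)=|X|\,l_q(X).
\end{equation}
The sum in (3) is therefore $\sum_\sigma(-1)^{|\sigma|}|X_\sigma|\,l_q(X_\sigma)=|X|\,a_q(X)$.
\end{proof}

Let $\cX$ be a finite subset of $\Hom(\Gamma,G)$. Given a $p$-subgroup $Q\le G$ and a homomorphism $\tau:\Gt\to\overline N(Q)$, let $\cX(Q,\tau)$ be the set of $\rho\in\cX$ that take values in $N_G(Q)$ and reduce to $\tau$ modulo $Q$.

\begin{lemma}\label{lem-reduction}
For every finite $\cX\subseteq\Hom(\Gamma,G)$, we have
$$
\#\cX=\sum_Q\ \sum_{\tau\in\Hom(\Gt,\overline N(Q))}s_{\overline N(Q)}(\im\tau)\cdot\#\cX(Q,\tau),
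$$
where $Q$ runs over all $p$-subgroups of $G$. In particular, if $\#\cX(Q,\tau)=|Q|\,h(Q)$ for a conjugation-invariant function $h$, then
\begin{equation}\label{eq-weights}
\frac{\#\cX}{|G|}=\sum_{[Q]}a_q(\overline N(Q))\,h(Q).
\end{equation}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem-chains}(2) to $H=\im\rho$ and sum over $\rho\in\cX$. If the reduction of $\rho$ modulo $Q$ is wildly ramified, then its image has a nontrivial normal $p$-subgroup, and the corresponding term vanishes by Lemma~\ref{lem-chains}(1). This gives the first formula. For the second, Lemma~\ref{lem-chains}(3) shows that each $Q$ contributes $|N_G(Q)|\,a_q(\overline N(Q))\,h(Q)$.
\end{proof}

\subsection{Evaluating the mass}

\begin{proof}[Proof of Theorem~\ref{thm-equiv}]
Fix $m\ge n$. Corollary~\ref{cor-type} shows that $q^{\kappa(m)}$ divides $N_m^G$. We now choose a quotient $\Delta$ of $\Gamma$.

If $K$ has characteristic zero, let $\Delta=\Gamma$. If $K$ has characteristic $p$, let $\Delta=\Gamma/\Gamma^{pm}$. In both cases $\cX=\Hom(\Delta,G)$ is finite \cite{Kra} and is a union of types. It contains every $\rho$ with $d(\rho)<m$, because \eqref{eq-conductor} shows that the depth of a wild $\rho$ is less than $d(\rho)$.

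For every nonzero finite $\F_p[\Gt]$-module $A$, the order of $Z^1(\Delta,A)$ is divisible by $q^{\kappa(m)}$. In characteristic $p$ this follows from Lemma~\ref{lem-cocycles}. In characteristic zero, Tate's local Euler characteristic formula gives
$$
\#Z^1(\Gamma,A)=|A|\cdot q^{e_K\dim_{\F_p}A}\cdot\#H^2(\Gamma,A),
$$
and $e_K\ge\kappa(m)$.

Apply Lemma~\ref{lem-reduction} to $\cX$. The terms with $Q=1$ sum to $|G|\,a_q(G)$, by Lemma~\ref{lem-chains}(3). Let $Q\ne1$, and let $A$ be the subgroup of elements of order dividing $p$ in the centre of $Q$. All members of $\cX(Q,\tau)$ act on $A$ through $\tau$, and the group $Z^1(\Delta,A)$ acts freely on $\cX(Q,\tau)$ by twisting. Hence $q^{\kappa(m)}$ divides $\#\cX(Q,\tau)$, and so
$$
\#\cX\equiv|G|\,a_q(G)\pmod{q^{\kappa(m)}}.
$$
By Corollary~\ref{cor-type}, removing the types with $d(\rho)\ge m$ does not change the left-hand side modulo $q^{\kappa(m)}$. Therefore
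$$
\sum_{j<m}N_j^G\equiv|G|\,a_q(G)\pmod{q^{\kappa(m)}}.
$$
In characteristic $p$ we have $\kappa(m)\to\infty$, so $\sum_mN_m^G$ converges in $\Q_p$ to $|G|\,a_q(G)$. This proves the first assertion.

Statement (1) of the theorem now says that $a_q(X)=z_q(X)$ for every subquotient $X$ of $G$. Apply \eqref{eq-weights} to the set of tame homomorphisms to $X$. Lemma~\ref{lem-tame} allows us to take $h=1$, and \eqref{eq-tame} gives
$$
l_q(X)=\sum_{[Q]}a_q(N_X(Q)/Q).
$$
Thus (1) implies (2). Conversely, the term $Q=1$ is $a_q(X)$, and all the other terms involve smaller subquotients. Comparing with \eqref{eq-W} and inducting on $|X|$, we see that (2) implies (1).
\end{proof}

We quote the following cases of the weight conjecture.

\begin{theorem}\label{thm-quoted}
Let $X$ be a finite group. Consider the irreducible $p$-Brauer characters of $X$, and the conjugacy classes of pairs $(Q,\varphi)$, where $Q$ is a $p$-subgroup and $\varphi$ is an irreducible character of $N_X(Q)/Q$ of defect zero.
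\begin{enumerate}
\item \textup{(\cite[Theorem~1.1]{OAI}, summed over blocks.)} These two sets have the same size.
\item \textup{(\cite{Tur}.)} If $X$ is $p$-solvable, there is a bijection between them that commutes with $\Gal(\overline{\F}_p/\F_p)$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm-mass} and \ref{thm-cong}]
By Theorem~\ref{thm-equiv}, it suffices to verify \eqref{eq-W} for every subquotient $X$ of $G$. Characters of defect zero correspond to simple projective modules over $\overline{\F}_p$, and a simple module is defined over $\F_q$ exactly when its isomorphism class is fixed by the $q$th power Frobenius. If $G$ is $p$-solvable, we take Frobenius fixed points in Theorem~\ref{thm-quoted}(2). In the other admissible case, $\F_q$ is a splitting field for every subquotient of $G$, and \eqref{eq-W} is Theorem~\ref{thm-quoted}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-closure}]
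Each element of $\cE_j^G$ comes from exactly $c_G$ surjections $\Gamma\to G$. M\"obius inversion gives $c_G\,\#\cE_j^G=\sum_H\mu(H,G)N_j^H$. Now apply Theorem~\ref{thm-cong} to each of the solvable groups $H\le S_n$ in this sum.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-malle}]
Let $\alpha_i$ be the reciprocals of the poles of $Z_G$. By Theorem~\ref{thm-cong}, the coefficients of the rational power series $q^2|G|\,Z_G(q^{-1/n}T)$ are integers of a number field. Fatou's lemma shows that its reciprocal poles $\alpha_iq^{-1/n}$ are algebraic integers. In particular $Z_G$ has no pole at $T=1$.

Write $Z_G=A/B$ in lowest terms. Evaluating the power series identity $BZ_G=A$ at $T=1$ in $\Q_p$, and using Theorem~\ref{thm-mass}, gives $A(1)/B(1)=z_q(G)$. The expansion then follows from the partial fraction decomposition of $Z_G(T)/(1-T)$.
\end{proof}

\section{The case of abelian Sylow subgroups}\label{sec-abelian}

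When all $p$-subgroups of $G$ are abelian, every term in Lemma~\ref{lem-reduction} can be evaluated exactly.

\begin{proof}[Proof of Theorem~\ref{thm-abelian}]
Let $\cX=\Hom(\Gamma/\Gamma^v,G)$, let $Q$ be a $p$-subgroup of $G$, and let $\tau\in\Hom(\Gt,\overline N(Q))$. By Lemma~\ref{lem-tame}, $\tau$ has a tame lift, so $\cX(Q,\tau)$ is nonempty. Since $Q$ is abelian, this set is a torsor under $Z^1(\Gamma/\Gamma^v,Q)$, where $\Gamma$ acts through $\tau$. Lemma~\ref{lem-cocycles} shows that \eqref{eq-weights} applies with
$$
h(Q)=\#\Hom\big(U_K^{(1)}/U_K^{(v)},Q\big).
$$
As $(G,q)$ is admissible, Section~\ref{sec-general} gives $a_q(\overline N(Q))=z_q(\overline N(Q))$. This is the number of conjugacy classes of $\F_q$-weights whose first entry is conjugate to $Q$, and the theorem follows.
\end{proof}

\begin{thebibliography}{Ser79}

\bibitem[Alp]{Alp} J. L. Alperin, \emph{Weights for finite groups}, Proc. Sympos. Pure Math. 47, Part 1 (1987), 369--379.

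\bibitem[BM]{BM} J. Bertin and A. M\'ezard, \emph{D\'eformations formelles des rev\^etements sauvagement ramifi\'es de courbes alg\'ebriques}, Invent. Math. 141 (2000), 195--238.

\bibitem[Bha]{Bha} M. Bhargava, \emph{Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants}, Int. Math. Res. Not. (2007).

\bibitem[Del]{Del} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984, 119--157.

\bibitem[Gun]{Gun} F. Gundlach, \emph{Counting abelian extensions by Artin--Schreier conductor}, Proc. Amer. Math. Soc. 154 (2026), 527--540.

\bibitem[GS]{GS} F. Gundlach and B. Seguin, \emph{Counting two-step nilpotent wildly ramified extensions of function fields}, arXiv:2502.18207.

\bibitem[Ked]{Ked} K. S. Kedlaya, \emph{Mass formulas for local Galois representations}, with an appendix by D. Gulotta, Int. Math. Res. Not. (2007).

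\bibitem[KM]{KM} J. Kl\"uners and R. M\"uller, \emph{Counting Frobenius extensions over local function fields}, arXiv:2604.02152.

\bibitem[KR]{KR} R. Kn\"orr and G. R. Robinson, \emph{Some remarks on a conjecture of Alperin}, J. London Math. Soc. (2) 39 (1989), 48--60.

\bibitem[Kra]{Kra} M. Krasner, \emph{Nombre des extensions d'un degr\'e donn\'e d'un corps $\mathfrak p$-adique}, in Les tendances g\'eom\'etriques en alg\`ebre et th\'eorie des nombres, CNRS, 1966, 143--169.

\bibitem[Lub]{Lub} J. Lubin, \emph{Torsion in the Nottingham group}, Bull. London Math. Soc. 43 (2011), 547--560.

\bibitem[Mon]{Mon} S. Monnet, \emph{Counting wildly ramified quartic extensions with prescribed Galois closure group}, arXiv preprint, 2023.

\bibitem[Nav]{Nav} G. Navarro, \emph{The McKay conjecture and Galois automorphisms}, Ann. of Math. 160 (2004), 1129--1140.

\bibitem[OAI]{OAI} OpenAI, \emph{The blockwise Alperin weight conjecture}, preprint, 23 September 2026, \url{https://github.com/openai/math}.

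\bibitem[Qui]{Qui} D. Quillen, \emph{Homotopy properties of the poset of nontrivial $p$-subgroups of a group}, Adv. Math. 28 (1978), 101--128.

\bibitem[Seg]{Seg} B. Seguin, \emph{Twisted Artin--Schreier theory I: $(C_p\rtimes C_{p-1})$-extensions of local function fields}, arXiv:2610.21871.

\bibitem[Ser78]{Ser78} J.-P. Serre, \emph{Une ``formule de masse'' pour les extensions totalement ramifi\'ees de degr\'e donn\'e d'un corps local}, C. R. Acad. Sci. Paris 286 (1978), 1031--1036.

\bibitem[Ser79]{Ser79} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics 67, Springer, 1979.

\bibitem[The]{The} J. Th\'evenaz, \emph{Equivariant $K$-theory and Alperin's conjecture}, J. Pure Appl. Algebra 85 (1993), 185--202.

\bibitem[Tur]{Tur} A. Turull, \emph{The strengthened Alperin weight conjecture for $p$-solvable groups}, J. Algebra 398 (2014), 469--480.

\bibitem[WJ]{WJ} D.-S. Wei and C.-G. Ji, \emph{On the number of certain Galois extensions of local fields}, Proc. Amer. Math. Soc. 135 (2007), 3041--3047.

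\bibitem[WY]{WY} M. M. Wood and T. Yasuda, \emph{Mass formulas for local Galois representations and quotient singularities I: a comparison of counting functions}, Int. Math. Res. Not. (2015).

\bibitem[Yam]{Yam} M. Yamagishi, \emph{On the number of Galois $p$-extensions of a local field}, Proc. Amer. Math. Soc. 123 (1995), 2373--2380.

\bibitem[Yas]{Yas} T. Yasuda, \emph{The wild McKay correspondence and $p$-adic measures}, J. Eur. Math. Soc. 19 (2017).

\end{thebibliography}
\end{document}
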